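\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Id}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\m}{\mathfrak m}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{A Carleson--Hunt theorem for almost every ellipsoid}
\author{Claude}
\date{Autonomous unpublished manuscript}

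\begin{abstract}
We prove that the maximal elliptical partial sum operator, averaged over the ellipsoid, is bounded on $L^p(\R^n)$ for $p_n<p<4$, where $p_n<2$ and $p_2=5/3$. Hence the Fourier series of each $f\in L^p(\T^n)$ converges almost everywhere and in norm for almost every ellipsoid. For a fixed ellipsoid the estimate is false whenever $p\ne2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cP$ be the cone of positive definite $n\times n$ matrices, which has dimension $d=n(n+1)/2$. For $A\in\cP$ put $\rho_A(\xi)=\frac12A\xi\cdot\xi$, and consider the elliptical partial sums and their maximal function
\begin{equation}
S^A_tf(x):=(2\pi)^{-n}\int_{\rho_A(\xi)\le t}\wh f(\xi)e^{ix\cdot\xi}\,d\xi,\qquad S_*^Af:=\sup_{t>0}|S_t^Af|.
\end{equation}
These are the Bochner--Riesz means of order zero. We prove the following.

\begin{theorem}\label{main}
For each $n\ge2$ there is $p_n<2$, with $p_2=5/3$, such that for $p_n<p<4$, every compact $\cK\subset\cP$ and every $f\in L^2\cap L^p(\R^n)$,
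\begin{equation}
\int_{\cK}\|S_*^Af\|_{L^p(\R^n)}^p\,dA\le C_{p,\cK}\|f\|^p_{L^p(\R^n)}.
\end{equation}
\end{theorem}

The pointwise convergence of Bochner--Riesz means is the problem behind Stein's square function \cite{St58}. Square function estimates, such as those of Carbery \cite{Ca} and of Gan, Oh and Wu \cite{GOW}, control the maximal operator at positive orders. The full conjectured range for $p\ge2$ has recently been announced; see \cite[Section 1.2]{Zh}. These estimates do not reach order zero, where for $n=1$ one has the theorem of Carleson and Hunt \cite{C,H}.

For $n\ge2$ and fixed $A$, Fefferman \cite{F71} showed that $S_t^A$ is unbounded on $L^p$ unless $p=2$. It follows that almost everywhere convergence fails for every $p<2$ (see \cite{St61,KT}). For $p>2n/(n-1)$ even the means of small positive order are unbounded \cite{He}. Almost everywhere convergence for $p=2$ is Lusin's problem. It is known along lacunary sequences \cite{CRV}, and it is false for some nearly flat metrics on $\T^n$ \cite{Zh}.

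Theorem \ref{main} shows that a given function meets these obstructions only for a null set of ellipsoids. It goes below $2$, and when $n\ge3$ it goes above $2n/(n-1)$. The closest earlier work that we know is that of Ryu \cite{Ry}, who uses almost every linear change of variables to treat Bochner--Riesz means below the critical index for large $p$. We do not solve Lusin's problem for the sphere itself, since our exceptional set depends on $f$. Nor do we claim that the range of $p$ is optimal.

\subsection{Applications}

\subsubsection{Multiple Fourier series}
On the torus put $S^A_tf(x)=\sum_{\rho_A(k)\le t}\wh f(k)e^{ik\cdot x}$. These are the spectral partial sums for a flat metric.

\begin{corollary}\label{cor1}
Let $p_n<p<4$ and $f\in L^p(\T^n)$. For almost every $A\in\cP$ we have $S_t^Af\to f$ as $t\to\infty$, both almost everywhere and in $L^p(\T^n)$.
\end{corollary}

\subsubsection{Dimension of the exceptional set of ellipsoids}

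\begin{corollary}\label{cor2}
There is $\delta_0=\delta_0(n)>0$ with the following property. Let $p_n<p\le2$, and let $f\in L^p(\T^n)$ or $f\in L^p(\R^n)$. Then $S_t^Af\to f$ almost everywhere for all $A$ outside a set of Hausdorff dimension at most $d-\delta_0$.
\end{corollary}

\subsection{A sketch of the main ideas}
We cut the multiplier into blocks, on which the distance to the ellipsoid lies roughly between $R^{-1-\eta}$ and $R^{-1}$. At this resolution the ellipsoid is flat on balls of radius $R^{-1/2-\eta}$. We show that, on average over $A$ and up to an error $R^{-c}$, only one such ball contributes at a given $(x,t)$. The proof combines a weighted $L^2$ estimate, in the spirit of \cite{CIW,LW}, with an inverse theorem for Fourier transforms along lines. Each block thus becomes a one-dimensional Carleson operator.

The number of blocks is unbounded, and they must be summed without loss. If the selected balls are nested, the sum is nearly a martingale. We estimate all these martingales at once by sorting phase space according to amplitude, as in the proofs of Carleson's theorem \cite{C,H,LT}. A second use of the average shows that nesting can fail only where the amplitude is very small.

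To leave $L^2$, we start this analysis at a scale $N$ that depends on the level set in question. The exceptional set then gains a power of $N$. The scales below $N$ cost only a power of $\log N$ in $L^4$, because the average over $A$ restores biorthogonality in every dimension.

\medskip
\noindent{\bf Organization of the paper.} Section 2 states the estimates in general form, and Section 3 reduces them to a sum of blocks. Section 4 treats one block. Section 5 builds the martingale, and Section 6 sums the blocks. The $L^4$ estimate and the inverse theorem are proved in two appendices.

\medskip
\noindent{\bf Notation.}

\noindent$\bullet$ $D=-i\nabla$, and $c_Q$ is the center of a cube $Q$. Exponents $c>0$ depend only on $n$ and may decrease from line to line.

\noindent$\bullet$ $M$ is the Hardy--Littlewood maximal operator and $M_{3/2}f=(M|f|^{3/2})^{2/3}$. The maximal operator along lines parallel to $v$ is $M^v$, and $\cC^vh=\sup_t|\Id_{(-\infty,t]}(v\cdot D)h|$.

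\noindent$\bullet$ $\vartheta$ is smooth and nonincreasing, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$. The function $\chi$ is smooth, with $\Id_{B(0,1)}\le\chi\le\Id_{B(0,2)}$.

\noindent$\bullet$ At a scale $R$, a \emph{tail} is a term that decays faster than every power of $R$.

\medskip
\noindent{\bf Some numbers.} We fix $\kappa=1/100$. The small numbers $\eta,\delta_0>0$ depend only on $n$ and are chosen in Proposition \ref{light}. We require $(1+\eta)^J=4$ for an integer $J$.

\section{General statement}

Let $\cK\subset\cP$ be a closed ball. Let $\mu$ be a probability measure on $\cK$ that gives mass $\lesssim r^{d-\delta_0}$ to each ball of radius $r$. Covering a slab by balls, we get
\begin{equation}\label{slab}
\mu\{A:|A\xi\cdot\zeta|\le r|\xi||\zeta|\}\lesssim r^{1/2},\qquad \xi,\zeta\ne0.
\end{equation}
Let $\m$ be the product of $\mu$ and Lebesgue measure on $\R^n$.

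\begin{theorem}\label{general}
The estimate $\|S_*^Af\|_{L^p(\m)}\lesssim\|f\|_p$ holds for $p_n<p\le2$. If $\mu$ is normalized Lebesgue measure on $\cK$, it holds for $p_n<p<4$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{general} implying the results of Section 1]
Theorem \ref{main} is immediate. Let $g$ be a trigonometric polynomial, and let $\wh\phi\in C_c^\infty$. For each $A$ and all small $\e$ we have $S_*^A[g\,\phi(\e\cdot)]\ge|\phi(\e\cdot)|S_*^Ag$. Letting $\e\to0$ and using Fatou's lemma transfers Theorem \ref{general} to such $g$. A second use of Fatou's lemma extends it to $L^p(\T^n)$, and likewise to $L^p(\R^n)$ for $p\le2$.

By density, $S_t^Af\to f$ at $\m$-almost every $(A,x)$. Dominated convergence then gives Corollary \ref{cor1}. If the Borel set of exceptional $A$ had dimension greater than $d-\delta_0$, Frostman's lemma would put an admissible $\mu$ on it. This proves Corollary \ref{cor2}.
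\end{proof}

For $N\ge4$ and $4^k\le t<4^{k+1}$ define the smoothed sums
\[
S_{t,N}f=\vartheta\big(N4^{-k}(\rho_A(D)-t)\big)f,\qquad S_{*,N}f=\sup_{t>0}|S_{t,N}f|.
\]
Note that $S_{*,N}f\lesssim N^{n+1}Mf$. Most of the paper is devoted to the next estimate.

\begin{theorem}\label{fine}
Let $0<\beta\le\beta_0(n)$, $N\ge N_0(\beta)$, $b=N^{-\beta}$ and $N'=N^{4^L}$, where $L\ge1$ is an integer. For each $f\in L^2(\R^n)$ there is a countable family $\cH$ of functions $h$ with unit vectors $\om_h$, all independent of $A$, such that
\begin{equation}\label{family}
\sum_{h\in\cH}\|h\|_2^2\lesssim(\log N)\|f\|_2^2,\qquad |h|\lesssim N^{-c}+Mf,
\end{equation}
and, with $\cC_\cH=\sup_{h\in\cH}\cC^{A\om_h}h$,
\begin{equation}\label{fineest}
\m\Big\{\sup_t|S_{t,N'}f-S_{t,N}f|>C,\ \ M_{3/2}f\le b^2,\ \ \cC_\cH\le b\Big\}\lesssim N^{-c}\|f\|_2^2.
\end{equation}
The constants do not depend on $L$, and $c$ does not depend on $\beta$.
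\end{theorem}

We may assume $\beta_0\le c/3$.

\section{Reductions}

\subsection{Directional estimates}
Let $\cN_K$ be the centered maximal operator over all tubes whose length is $K$ times their width. Clearly $\cN_K\lesssim K^nM$. In the plane its norm on $L^2$ is $O(\log K)$ \cite{Co,Str}.

\begin{lemma}\label{dir}
Let $\om\ne0$.
\begin{enumerate}
\item[(i)] If $1<q<\infty$, $0\le\gamma<q-1$ and $h$ is supported in $G$, then
$\int(\cC^vh)^q(M^v\Id_G)^{-\gamma}\lesssim\|h\|_q^q$ uniformly in $v$.
\item[(ii)] If $g\ge0$ and $K\ge2$, then $M^{A\om}g\lesssim\cN_Kg+E_K$ with $\|E_K\|_{L^2(\m)}^2\lesssim K^{-1/2}\|g\|_2^2$.
\item[(iii)] If $y,\delta>0$, then $\m\{\cC^{A\om}h>y,\ Mh\le\delta y\}\lesssim\delta^cy^{-2}\|h\|_2^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) On a line parallel to $v$ that meets $G$ in positive measure, $(M^v\Id_G)^{\gamma/(q-1)}$ is an $A_1$ weight with a uniform constant. So $(M^v\Id_G)^{-\gamma}$ is uniformly in $A_q$, and it equals $1$ almost everywhere on $G$. Now use the theorem of Hunt and Young \cite{HY} that the Carleson operator is bounded on $L^q(w)$ for $w\in A_q$.

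(ii) Take $\phi\ge\Id_{[-1,1]}$ with $\wh\phi\in C_c^\infty(\R)$. Then $M^{A\om}g\lesssim\sup_{k\in\Z}\wh\phi(2^kA\om\cdot D)g$, where we may take $|\om|=1$. Inserting $\chi(2^kD/K)$ gives an operator dominated by $\cN_K$. For the complementary parts, take the square sum in $k$. By Plancherel and \eqref{slab}, it remains to note that $\sum_{2^k|\xi|\ge K}(2^k|\xi|)^{-1/2}\lesssim K^{-1/2}$. This is the argument of \cite{CDR}.

(iii) We may take $y=1$ and $\delta$ small. Put $\e=1/(20n)$ and $G=\{|h|>\delta^\e\}$. By (i) with $q=4$ and $\gamma=0$, the function $h\Id_{G^c}$ contributes $\lesssim\delta^{2\e}\|h\|_2^2$. By (i) with $q=2$ and $\gamma=1/2$, the function $h\Id_G$ contributes $\lesssim\delta^{\e/2}\|h\|_2^2$ outside $\{M^{A\om}\Id_G>\delta^\e\}$. Take $K=\delta^{-1/(2n)}$. Where $Mh\le\delta$ we have $\cN_K\Id_G\lesssim\delta^{1/2-\e}$. So by (ii) the remaining set has measure $\lesssim\delta^{1/(4n)-4\e}\|h\|_2^2$.
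\end{proof}

The next lemma is proved in Appendix A.

\begin{lemma}\label{L4}
We have $\int_\cK\|S_{*,N}f\|_4^4\,dA\lesssim(\log N)^5\|f\|_4^4$.
\end{lemma}

\subsection{Proof of Theorem \ref{fine} implying Theorem \ref{general}}
Let $|f|\le\la^{-1}\Id_\Omega$ with $|\Omega|<\infty$. By restricted weak type interpolation, it suffices to bound $\m\{S_*^Af>C+1\}$ by $\la^{-p}|\Omega|$, with $p>2$ for large $\la$ and $p<2$ for small $\la$. Intermediate $\la$ follow by monotonicity. We have $S_*^Af\le\liminf_{L}S_{*,N'}f$. So by \eqref{fineest} and Fatou's lemma we need to bound, uniformly in $L$,
\begin{equation}\label{three}
N^{-c}\la^{-2}|\Omega|+\m\big(\{S_{*,N}f>1\}\cup\{M_{3/2}f>b^2\}\cup\{\cC_\cH>b\}\big).
\end{equation}
By Lemma \ref{dir}(i) with $q$ large depending on $\beta$,
\begin{equation}\label{low}
\sum_h\m\big\{\cC^{A\om_h}(h\Id_{\{|h|\le Cb^2\}})>b/2\big\}\lesssim b^{q-4}(\log N)\|f\|_2^2\lesssim N^{-c}\la^{-2}|\Omega|.
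\end{equation}

\emph{Large $\la$.} Take $N=\la^k$ with $k>0$, and $\beta$ so small that $b^2\ge1/\la$. Then $M_{3/2}f\le b^2$ everywhere and $|h|\lesssim b^2$, so \eqref{low} controls $\cC_\cH$. If $k$ is small, then $S_{*,N}f\le1$ and \eqref{three} is $\lesssim\la^{-2-ck}|\Omega|$. For Lebesgue measure we take $k$ large instead. Lemma \ref{L4} then gives the bound $(\log\la)^5\la^{-4}|\Omega|$.

\emph{Small $\la$.} Take $N=\la^{-k}$ with $k$ small. The set $\{M_{3/2}f>N^{-n-2}\}$ has measure $\lesssim\la^{-7/4}|\Omega|$. Outside it we have $S_{*,N}f\le1$, and also $Mh\lesssim N^{-c}$ because $MMf\lesssim M_{3/2}f$. If $\beta$ is small, Lemma \ref{dir}(iii) and \eqref{family} bound the rest of \eqref{three} by $N^{-c}\la^{-2}|\Omega|=\la^{-2+ck}|\Omega|$. This gives some $p_n<2$.

\emph{Small $\la$ in the plane.} Take $N=\la^{-k}$ with $k$ large, and $\beta$ such that $b=\la^\e$ with $\e$ arbitrarily small. Li and Wu \cite[Theorem 1.3]{LW} proved that the maximal Bochner--Riesz operator of each order $\beta>0$ is bounded on $L^{5/3}(\R^2)$. By subordination, $S_{*,N}f$ is at most $CN^\beta$ times this operator for the form $\rho_A$. So the first two sets in \eqref{three} have measure $\lesssim\la^{-5/3-C\e}|\Omega|$.

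For dyadic $y$ with $b^2\le y\lesssim1/\la$ put $G_h=\{y<|h|\le2y\}$. In view of \eqref{low}, it remains to bound the measure $m_y$ of $\{\sup_h\cC^{A\om_h}(h\Id_{G_h})>b^2\}$. By \eqref{family}, $\sum_h|G_h|\lesssim y^{-2}\la^{-2-\e}|\Omega|$. Lemma \ref{dir}(i) with $q=1+\e$ therefore gives
\[
m_y\lesssim\la^{-C\e}y^{-1}\la^{-2}|\Omega|.
\]
For a second bound, use Lemma \ref{dir}(i) with $q$ large and $\gamma=q-2$. The points where $M^{A\om_h}\Id_{G_h}\le b^3/y$ contribute $\lesssim b^{q-6}y^2\sum_h|G_h|\lesssim|\Omega|$. At the other points use Lemma \ref{dir}(ii) with $K=\la^{-10}$; the terms $E_K$ again contribute $\lesssim|\Omega|$. All the $G_h$ lie in $G=\{M\Id_\Omega\gtrsim\la y\}$, and $|G|\lesssim|\Omega|/(\la y)$. The $L^2$ bound for $\cN_K\Id_G$ now gives
\[
m_y\lesssim|\Omega|+\la^{-C\e}y\la^{-1}|\Omega|.
\]
Together the two bounds give $m_y\lesssim\la^{-3/2-C\e}|\Omega|$. Hence we may take $p_2=5/3$. \qed

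\subsection{Blocks}
For $4^k\le t<4^{k+1}$, the multiplier of $S_{t,N'}-S_{t,N}$ is supported where $|\xi|\sim2^k$. Split $f$ smoothly into pieces $f_\nu$ with Fourier support in balls $B(\xi_\nu,|\xi_\nu|/10)$. Each $k$ involves $O(1)$ pieces, and each piece occurs for $O(1)$ values of $k$. Moreover $\sum\|f_\nu\|_2^2\lesssim\|f\|_2^2$, $Mf_\nu\lesssim Mf$ and $M_{3/2}f_\nu\lesssim M_{3/2}f$.

We rescale to $k=0$, telescope through the scales $N^{(1+\eta)^i}$, and sort $i$ modulo $J$. Theorem \ref{fine} then follows from the next statement, on taking the union of the families $\cH$.

\begin{proposition}\label{blocks}
Let $\wh f$ be supported in $B(\xi_*,|\xi_*|/10)$ with $|\xi_*|\sim1$. Let $N\le R_1\le N^4$, $R_{j+1}=R_j^4$ and
\[
\psi_j(u)=\vartheta(R_j^{1+\eta}u)-\vartheta(R_ju).
\]
Then Theorem \ref{fine} holds for $\sum_{j=1}^L\psi_j(\rho_A(D)-t)f$ in place of $S_{t,N'}f-S_{t,N}f$, and with the condition $M_{3/2}f\lesssim b^2$.
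\end{proposition}

From now on $f$ is as in this proposition, and $U=B(\xi_*,|\xi_*|/4)$.

\begin{definition}
A set of pairs $(A,x)$ is \emph{negligible} if its measure is $\lesssim N^{-c}\|f\|_2^2$. A sequence of functions $e_j(A,x)$ is an \emph{error} if $\|e_j\|_{L^2(\m)}\lesssim R_j^{-c}\|f\|_2$.
\end{definition}

By Chebyshev's inequality, outside a negligible set an error is at most $R_j^{-c}$ for all $j$.

\section{One block}

\subsection{The flat operators}
Put $R_0=R_1^{1/4}$. For $0\le j\le L$ let
\[
w_j=R_j^{-1/2-\eta},\qquad \ell_j\sim R_j^{1+3\eta},\qquad r_j\sim R_j^{-1-2\eta},
\]
where $\ell_j$ and $r_j$ are powers of two. We use one translated dyadic grid in space and one in frequency; the translations are chosen in Lemma \ref{grid}. Let $\cD_j$ be the spatial cubes of side $\ell_j$ and $\cQ_j$ the frequency cubes of side $r_j$. Write $Q_j(\xi)$ for the cube of $\cQ_j$ containing $\xi$. When $j$ is fixed we drop it from $R,w,\ell,r$.

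For $Q\in\cQ_j$ with $Q\subset2U$, let $\om=\om(Q)$ be a point of $\frac{w}{10n}\Z^n$ nearest to $c_Q$. Define
\[
\chi_\om=\chi\big((D-\om)/w\big),\qquad T_Q=\psi_j\big(A\om\cdot(D-c_Q)\big)\chi_\om .
\]
Since $\vartheta$ is an average of indicators of half-lines,
\begin{equation}\label{dom}
|T_Qh|\le2\,\cC^{A\om}\chi_\om h,\qquad\text{and}\qquad\sum_\om\|\chi_\om h\|_2^2\lesssim\|h\|_2^2 .
\end{equation}
We also have, for every $m$,
\begin{equation}\label{psi}
\psi_j(0)=0,\qquad|\wh{\psi_j}(\tau)|\lesssim_m(R+|\tau|)^{-1}(1+R^{-1-\eta}|\tau|)^{-m}.
\end{equation}
In particular, up to tails, the kernels of the $j$th block are supported in $B(0,R^{1+2\eta})$.

\begin{lemma}\label{flat}
Let $T_{Q,\xi}$ be either $\psi_j(\rho_A(D)-\rho_A(\xi))\chi_\om$ or $\psi_j(A\xi\cdot(D-\xi))\chi_\om$, where $\om=\om(Q)$. Then
$\big\|\sup_{Q}\sup_{\xi\in Q}|T_{Q,\xi}h-T_Qh|\big\|_2\lesssim R^{-\eta}\|h\|_2$.
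\end{lemma}

\begin{proof}
The arguments of $\psi_j$ differ by a function $\Phi$ with $|\partial^\alpha\Phi|\lesssim w^{2-|\alpha|}$ on $B(\om,2w)$. Expand $\psi_j$ in its Fourier integral and use \eqref{psi}. Since $R^{1+\eta}w^2=R^{-\eta}$, the difference is $\lesssim R^{-\eta}M^{A\om}M[\chi((D-\om)/2w)h]$. Now take the square sum in $\om$.
\end{proof}

\subsection{The light part}
We need two tools. Let $u$ have Fourier support in $U\cap\{|\rho_A-t|\le1/R\}$. Split it smoothly into pieces $u_\theta$ on frequency cubes $\theta$ of side $R^{-1/2}$. Split each $u_\theta$ into wave packets $u_T$ by a band-limited partition of unity adapted to $R^{1/2}\times\dots\times R^{1/2}\times R$ tubes $T$ parallel to $Ac_\theta$. Let $T^*=R^\eta T$. The first tool is essentially due to Carbery, Iliopoulou and Wang \cite{CIW}.

\begin{lemma}\label{weighted}
Let $\mathbb W$ be a set of these tubes in a ball of radius $O(\ell)$. If $|E\cap T^*|\le\delta|T|$ for all $T\in\mathbb W$, then, up to a tail,
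$\int_E|\sum_{T\in\mathbb W}u_T|^2\lesssim R^{C\eta}\delta^{2/(n+1)}\|u\|_2^2$.
\end{lemma}

\begin{proof}
Let $q=2(n+1)/(n-1)$. By pigeonholing, assume that the $u_T$ have comparable $L^2$ norms and comparable $L^q$ norms. Let $Y_m$ be the union of the $R^{1/2}$-cubes meeting $\sim m$ of the tubes $\frac12T^*$. Refined decoupling \cite[Theorem 4.2]{GIOW} states that
\[
\Big\|\sum u_T\Big\|_{L^q(Y_m)}\lesssim R^{C\eta}m^{\frac12-\frac1q}\Big(\sum\|u_T\|_q^q\Big)^{1/q}.
\]
We have $m|E\cap Y_m|\lesssim\delta|T|\,\#\mathbb W$ and $\|u_T\|_q\lesssim|T|^{1/q-1/2}\|u_T\|_2$. Apply H\"older's inequality on $E\cap Y_m$ and sum over dyadic $m$.
\end{proof}

For a unit vector $v$ and $y\in v^\perp$, write $\wt h_v(y,\alpha)=\int h(y+\tau v)e^{-i\alpha\tau}d\tau$. The second tool is proved in Appendix B.

\begin{lemma}\label{inverse}
Let $v$ be a random unit vector with bounded density. Let $\alpha$ be a random real function defined on a subset of $v^\perp$, such that $|\{y:\alpha(y)\in I\}|\le\e$ for every unit interval $I$. Then for every fixed $h$ supported in $B(0,1)$,
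\[
\E\int|\wt h_v(y,\alpha(y))|^2dy\lesssim\e^{c_0}\|h\|_2^2,\qquad c_0=c_0(n)\in(0,1).
\]
\end{lemma}

Let $\phi$ be smooth, supported in $\frac12U$ and equal to $1$ on the support of $\wh f$. For $B\in\cD_j$ put $h_B=\phi(D)(\Id_Bf)$, so that $f=\sum_Bh_B$. Let $z=R^{-3/4}$. Let $\Xi_0(B)$ be a maximal $z$-separated set of points $\xi$ with
\[
\int_{B(\xi,z)}|\wh{h_B}|^2>R^{-\kappa}\|\Id_Bf\|_2^2 .
\]
It has $O(R^\kappa)$ points. Let $0\le m_B\le1$ be smooth at scale $z$, equal to $1$ within $2z$ of $\Xi_0(B)$ and supported within $4z$ of it. The \emph{light part} of $h_B$ is $g_B=(1-m_B)(D)h_B$.

\begin{proposition}\label{light}
If $\eta$ and $\delta_0$ are small, then $\sup_t|\psi_j(\rho_A(D)-t)\sum_Bg_B|$ is an error.
\end{proposition}

\begin{proof}
Up to tails, $g_B$ and its contribution live in $3B$. So we fix $B$, write $g=g_B$, and normalize $\|\Id_Bf\|_2=1$. First let $A$ be uniformly distributed on a ball slightly larger than $\cK$.

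Apply the fundamental theorem of calculus on $t$-intervals of length $1/R$. At the cost of a factor $R^\eta$, this replaces the supremum by $\sup_i|u_i|$. Here $u_i=\psi(\rho_A(D)-t_i)g$, the $t_i$ form a progression of step $1/R$, and $\psi$ is $\psi_j$ or $R^{-1-\eta}\psi_j'$. Note that $\sum_i\|u_i\|_2^2\lesssim1$. We must bound $\E\sum_i\int_{E_i}|u_i|^2$ for disjoint sets $E_i\subset3B$ depending on $A$. Put $\e=R^{-\kappa/4}$ and $\delta=\e^{c_0/4}$.

\emph{Large sets.} There are $O(1/\e)$ indices with $|E_i|>\e|B|$. Every $z$-ball carries $|\wh g|^2$-mass at most $R^{-\kappa}$. So \eqref{slab} gives
\[
\E\sup_i\|u_i\|_2^4\lesssim\E\iint_{|\rho_A(\xi)-\rho_A(\xi')|\le2/R}|\wh g(\xi)\wh g(\xi')|^2\lesssim R^{-\kappa}+(Rz)^{-1/2}.
\]
These indices contribute $\lesssim R^{-\kappa/4}$. From now on $|E_i|\le\e|B|$.

\emph{Sparse tubes.} By Lemma \ref{weighted}, the packets of $u_i$ with $|E_i\cap T^*|\le\delta|T|$ contribute $\lesssim R^{C\eta}\delta^{2/(n+1)}$ in total.

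\emph{Dense tubes.} The other packets are estimated by orthogonality. Fix $\theta$ and let $v=Ac_\theta/|Ac_\theta|$. Let $Y_i\subset v^\perp$ be the $R^{1/2+3\eta}$-neighborhood of the projection of the union of the dense tubes $T^*$ belonging to $(i,\theta)$. The density condition and the disjointness of the $E_i$ give
\begin{equation}\label{shadow}
|Y_i|\lesssim R^{C\eta}\e\delta^{-1}\ell^{n-1},\qquad\sum_i\Id_{Y_i}\lesssim R^{C\eta}\delta^{-1}.
\end{equation}
On the Fourier support of $u_{i,\theta}$, the number $v\cdot\xi$ lies in an interval $I_i$ of length $\sim1/R$. These intervals have bounded overlap. By \eqref{psi}, the kernel of $\psi(\rho_A(D)-t_i)$ localized to $\theta$ is a tail at distance $R^{1/2+3\eta}$ from the line $\R v$. Hence, up to tails, the sum of $\|u_{i,T}\|_2^2$ over all $i$ and all dense tubes of $\theta$ is
\[
\lesssim\sum_i\int_{Y_i}\int_{I_i}|\wt{(g_\theta)}_v(y,\alpha)|^2\,d\alpha\,dy .
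\]
Rescale $3B$ into the unit ball. By \eqref{shadow}, the region of integration is covered by $O(R^{C\eta}/\delta)$ strips $\{(y,\alpha(y)+s):0\le s\le1\}$, where each $\alpha$ satisfies the hypothesis of Lemma \ref{inverse} with $R^{C\eta}\e/\delta$ in place of $\e$. The expectation is therefore $\lesssim R^{C\eta}\e^{c_0/2}\|g_\theta\|_2^2$, and we sum in $\theta$.

Thus $\Psi(A)=\|\sup_t|\psi_j(\rho_A(D)-t)g|\|_2$ satisfies $\E\Psi^2\lesssim R^{C\eta-c_1}$, with $C$ and $c_1>0$ depending only on $n$. Since $\Psi$ has Lipschitz constant $O(R^2)$, averaging over balls of radius $R^{-3}$ gives $\int\Psi^2d\mu\lesssim R^{3\delta_0+C\eta-c_1}+R^{-2}$. We now fix $\eta$ and $\delta_0$ small.
\end{proof}

\subsection{Only one flat piece contributes}

\begin{proposition}\label{one}
For each $B\in\cD_j$ there is a set $\Xi(B)\subset\frac34U$ of $O(R^\kappa)$ points, independent of $A$, and there are subsets
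\[
\Xi(B,A,t)\subset\{\xi'\in\Xi(B):|\rho_A(\xi')-t|\le R^{-2/3}\}
\]
of diameter at most $w/4$, with the following property. For some error $e_j$,
\begin{equation}\label{serve}
|\psi_j(\rho_A(D)-t)f(x)-T_{Q_j(\xi)}f(x)|\le e_j(A,x)
\end{equation}
whenever $x\in B$, $\xi\in U$, $\rho_A(\xi)=t$ and $\Xi(B,A,t)\subset B(\xi,w/2)$.
\end{proposition}

\begin{proof}
Let $\Xi(B)$ be the union of the $\Xi_0(B')$ with $B'\subset3B$. By \eqref{slab}, if $\xi',\xi''\in2U$ and $|\xi'-\xi''|>w/4$, then
\begin{equation}\label{res}
\mu\{A:|\rho_A(\xi')-\rho_A(\xi'')|\le2R^{-2/3}\}\lesssim R^{-1/15}.
\end{equation}
Call $A$ bad for $B$ if this event occurs for such a pair in $\Xi(B)$. The bad $A$ have measure $\lesssim R^{2\kappa-1/15}$. For them we put $\Xi(B,A,t)=\varnothing$ and absorb both terms of \eqref{serve} into $e_j$. This is allowed because, up to tails, their suprema have $L^2(B)$ norm $\lesssim R^\eta\|f\|_{L^2(3B)}$.

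For the other $A$, let $\Xi(B,A,t)$ consist of all $\xi'\in\Xi(B)$ with $|\rho_A(\xi')-t|\le R^{-2/3}$. Let $\om=\om(Q_j(\xi))$. The hypothesis on $\xi$ implies that $\psi_j(\rho_A(D)-t)(1-\chi_\om)$ annihilates $h_{B'}-g_{B'}$ for $B'\subset3B$. For the other $B'$ these functions contribute tails on $B$. The light parts contribute an error, by Proposition \ref{light} and the bound $|\chi_\om h|\lesssim Mh$. So we may insert $\chi_\om$ in the first term of \eqref{serve}, and Lemma \ref{flat} finishes the proof.
\end{proof}

\section{A martingale in phase space}

\subsection{Local Fourier series}
For a spatial cube $B$ of side $\ell$ and a frequency cube $Q$, let $\Pi_{B,Q}$ be the orthogonal projection onto the span of the functions $\Id_Be^{ix\cdot\zeta}$ with $\zeta\in Q\cap\frac{2\pi}\ell\Z^n$.

A \emph{node} of level $j$ is a pair $(B,P)\in\cD_j\times\cQ_{j-1}$. Define the contraction
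\[
\Theta_j=\sum_{(B,P)}\ \sum_{B'\in\cD_{j-1},\,B'\subset B}\Pi_{B',P}\Pi_{B,P},
\]
and put $f^L=f$ and $f^{j-1}=\Theta_jf^j$. For $B\in\cD_j$ and $Q\in\cQ_j\cup\cQ_{j-1}$ let $F_{B,Q}=\Pi_{B,Q}f^j$. Then
\begin{equation}\label{rec}
F_{B,P}=\sum_{Q\in\cQ_j,\,Q\subset P}F_{B,Q}\quad\text{(orthogonally)},\qquad F_{B',P}=\Pi_{B',P}F_{B,P}.
\end{equation}
Whenever the operators $T_Q$ are involved, we consider only nodes with $P\cap U\ne\varnothing$, and only $\om=\om(Q)$ with $Q\subset P$.

\begin{lemma}\label{grid}
The grids can be chosen independently of $A$ so that the following holds. The function equal to $\sup_P\sup_{Q\subset P}|T_Q(f-F_{B,P})|$ on each $B\in\cD_j$ is an error. Moreover, the functions $e_{B,P,\om}=|\chi_\om F_{B,P}-\Id_B\chi_\om f|$ of level $j$ satisfy
$\sum\|e_{B,P,\om}\|_2^2\lesssim R_j^{-c}\|f\|_2^2$.
\end{lemma}

\begin{proof}
Translate the two grids independently and uniformly at random, and write $f_Q=\Id_Q(D)f$. For cubes of sides $\ell$ and $r$ we claim that
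\begin{equation}\label{random}
\E\sum_{B,Q}\|\Pi_{B,Q}f-\Id_Bf_Q\|_2^2\lesssim(\ell r)^{-1/2}\|f\|_2^2.
\end{equation}
The sum equals $2\|f\|_2^2-2\operatorname{Re}\sum\langle\Pi_{B,Q}f,f_Q\rangle$. Averaged over spatial translations, $\sum_B\Pi_{B,Q}$ becomes the multiplier $\sum_{\zeta\in Q}k(\ell(\xi-\zeta))$. Here $\zeta\in\frac{2\pi}\ell\Z^n$ and $k(\xi)=\prod_i(2\sin(\xi_i/2)/\xi_i)^2$, and the sum over all $\zeta$ is $1$. The points $\xi$ and $\zeta$ lie in different frequency cubes with probability $\lesssim(|\xi-\zeta|/r)^{1/2}$. This gives \eqref{random}.

Next, $\|f-\Theta_jf\|_2^2\le\sum\|\Pi_{B',P}f-\Id_{B'}\Pi_{B,P}f\|_2^2$, which is controlled by two instances of \eqref{random}. Also $\|f-f^j\|_2\le\sum_{i>j}\|f-\Theta_if\|_2$. By Markov's inequality we can choose the grids so that, for all $j$, each of the following is $\lesssim R_j^{-c}\|f\|_2^2$:
\begin{enumerate}
\item $\sum_{B,P}\|F_{B,P}-\Id_Bf_P\|_2^2$;
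\item the integral of $\sum_P|f_P|^2$ within $R_j^{1+2\eta}$ of the boundaries of the cubes of $\cD_j$;
\item the integral of $|\wh f|^2$ within $3w_j$ of the boundaries of the cubes of $\cQ_{j-1}$.
\end{enumerate}
For $T=T_Q$ or $T=\chi_\om$ write
\[
TF_{B,P}-\Id_BTf=T(F_{B,P}-\Id_Bf_P)+[T,\Id_B]f_P+\Id_BT(f_P-f).
\]
Up to tails, the commutator sees only the part of $f_P$ within $R_j^{1+2\eta}$ of $\partial B$. By \eqref{dom}, the three terms are controlled by (1), (2) and (3) respectively.
\end{proof}

Let $\E_j$ denote averaging over the cubes of $\cD_j$.

\begin{lemma}\label{diff}
Let $(B,P)$ be a node of level $j$, let $Q\in\cQ_j$ with $Q\subset P$, and let $\xi\in Q$.
\begin{enumerate}
\item[(i)] With $\chi^Q=\chi(R^{1+3\eta/2}(D-c_Q))$, we have $\|(1-\chi^Q)F_{B,Q}\|_2\lesssim R^{-\eta/4}\|F_{B,Q}\|_2$.
\item[(ii)] On $B$ put $X=(\E_{j-1}-\E_j)[e^{-ix\cdot\xi}T_Q(F_{B,P}-F_{B,Q})]$. Then $\sup_{Q,\xi}|X-e^{-ix\cdot\xi}T_Qf|$ is an error.
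\end{enumerate}
\end{lemma}

\begin{proof}
Let $G$ be $e^{-ix\cdot c_Q}F_{B,Q}$ or $e^{ix\cdot(\xi-c_Q)}\Id_B$. Bernstein's inequalities in each variable give
\[
\|G(\cdot+y)-G\|_2\lesssim(r|y|)^{1/2}\|G\|_2.
\]
This implies (i). By \eqref{psi}, the kernel $K$ of $T_Q$, demodulated by $c_Q$, has mean zero and satisfies $\int|K(y)||y|^{1/2}dy\lesssim R^{(1+\eta)/2}$. So $T_Q$ gains a factor $R^{-\eta/2}$ in $L^2$ on $F_{B,Q}$, and $T_Q^*$ gains the same factor on $e^{ix\cdot\xi}\Id_B$. Hence both $T_QF_{B,Q}$ and the term with $\E_j$ are errors.

Finally, if $g$ has Fourier support in $B(0,3w_j)$, then
\begin{equation}\label{osc}
|g-\E_{j-1}g|\lesssim w_j\ell_{j-1}Mg\lesssim R_j^{-1/4}Mg.
\end{equation}
So (ii) follows from \eqref{dom} and Lemma \ref{grid}.
\end{proof}

\subsection{Boxes and amplitudes}
A \emph{box} is a pair $(I,Q)$, where $Q\in\cQ_j$ and $I$ is a spatial dyadic cube with side in $[\ell_j,\ell_{j+1}]$. Here $\ell_{L+1}=\ell_L$. We say that $(I,Q)$ \emph{precedes} $(I',Q')$ if $I\supset I'$ and $Q\subset Q'$. All boxes arise from those with $j=L$ by two moves. One bisects the sides of $I$. The other merges the boxes $(B,Q)$, $Q\subset P$, into the node $(B,P)$.

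Write $\langle g\rangle_I$ for the mean of $g$ over $I$. Put $s(B,Q)=\langle|F_{B,Q}|^2\rangle_B$ when $j=L$. For a node $(B,P)$ and a box $(I,P)$ with $I\subset B$, define inductively
\[
s(B,P)=\sum_{Q\subset P}s(B,Q),\qquad s(I,P)=\langle|F_{B,P}|^2\rangle_I+s(B,P)-\langle|F_{B,P}|^2\rangle_B .
\]
By \eqref{rec} and induction, $s(B,Q)\ge\langle|F_{B,Q}|^2\rangle_B$ and $s(I,P)\ge\langle|F_{B,P}|^2\rangle_I$. Both moves conserve the mass $|I|s$, and a bisection multiplies $s$ by at most $2^n$. Note also that
\begin{equation}\label{V}
V(B,Q):=s(B,P)-s(B,Q)\ge\langle|F_{B,P}-F_{B,Q}|^2\rangle_B .
\end{equation}

Call a box \emph{$a$-maximal} if $s>a^2$ on it, but on no other box preceding it. No $a$-maximal box precedes another, so conservation of mass gives
\begin{equation}\label{bessel}
\sum_{(I,Q)\ a\text{-maximal}}|I|\,s(I,Q)\le\|f\|_2^2,\qquad\sum_{(I,Q)\ a\text{-maximal}}|I|\le a^{-2}\|f\|_2^2.
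\end{equation}
We use two amplitudes, both independent of $A$. For a node, $a_0(B,P)$ is the least dyadic number $a$ such that $s\le a^2$ on all boxes preceding it, including itself. (If $s$ vanishes on all of them, then $F_{B,P}=0$ and we ignore the node.) For a frequency cube $P$, put
\[
\sigma_P(x)=\sup\{s(I,Q)^{1/2}:Q\subset P,\ x\in3I\}.
\]
This increases with $P$. If $\sigma_P(x)>a$, then $x\in3I$ for an $a$-maximal box $(I,Q)$ with $Q\subset P$. At a node of level $j$ we abbreviate $F=F_{B,P}$ and $u=(\E_{j-1}|F|^2)^{1/2}$.

\begin{lemma}\label{energy}
Let $a$ be dyadic.
\begin{enumerate}
\item[(i)] The sum of $\|F\Id_{\{u>a\}}\|_2^2$ over all nodes with $a_0\le a$ is at most $\|f\|_2^2$.
\item[(ii)] Let $Q_j\subset Q_{j-1}\subset\dots\subset Q_0$ with $Q_l\in\cQ_l$, and let $B_l\in\cD_l$ be the cube containing $x$. Then
$\E_j\sum_{l\le j}V(B_l,Q_l)\Id_{\{a_0(B_l,Q_{l-1})\le a\}}\le2^na^2$.
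\item[(iii)] Each node has a cube $Q^\circ\subset P$ such that the sum of $\|F-F_{B,Q^\circ}\|_2^2$ over all nodes with $a_0=a$ is $\lesssim\|f\|_2^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $a_0\le a$, the set $\{u>a\}$ is covered by cubes $I\subset B$ for which $(I,P)$ is $a$-maximal. Apply \eqref{bessel}.

(ii) Follow $s$ along the boxes $(I,Q_l)$ with $x\in I$. A bisection is a martingale step, and a merge adds the amount $V(B_l,Q_l)$, which is known in advance. Stop when a bisection takes $s$ above $a^2$, or just before a merge would do so. We may assume that $s$ starts at or below $a^2$, since otherwise the sum vanishes. The stopped value is then at most $2^na^2$, and its mean bounds the mean of the amounts added.

(iii) A node with $a_0=a$ is preceded by an $(a/2)$-maximal box $(I,Q)$. If this box is the node itself, take any $Q^\circ$. Otherwise take $Q^\circ\supset Q$. By (ii) and \eqref{V}, the nodes assigned to $(I,Q)$ contribute $\lesssim a^2|I|$. Apply \eqref{bessel}.
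\end{proof}

\section{Summing the blocks}

Let $a_*$ be the dyadic number in $[N^{-\kappa},2N^{-\kappa})$.

\subsection{The size of one term}

\begin{lemma}\label{jump}
There is a family $\cH$ satisfying \eqref{family} such that the following holds outside a negligible set. For all $Q\in\cQ_j$ and $P\in\cQ_{j-1}$ with $Q\subset P$,
\begin{align}
|T_Qf(x)|&\lesssim\sigma_P(x)^c+R_j^{-c}\qquad\text{if }\sigma_P(x)\le a_*,\label{j1}\\
|T_Qf(x)|&\lesssim N^{-c}+Mf(x)+\cC_\cH(x).\label{j2}
\end{align}
\end{lemma}

\begin{proof}
By Lemma \ref{grid} we may replace $f$ by $F=F_{B,P}$, where $x\in B$. Let $\chi^\circ=\chi^{Q^\circ}$. The multiplier of $\psi_j(A\om\cdot(D-c_Q))\chi^\circ$ is a normalized bump function, so
\begin{equation}\label{bump}
|T_Q\chi^\circ g|\lesssim M(\chi_\om g).
\end{equation}
For dyadic $a\ge a_0$ write
\begin{equation}\label{layers}
F=\chi^\circ(F\Id_{\{u\le a_0\}})+\sum_{a_0\le y\le a}G_y+F\Id_{\{u>a\}},
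\end{equation}
where $y$ is dyadic, $G_{a_0}=(1-\chi^\circ)(F\Id_{\{u\le a_0\}})$, and $G_y=F\Id_{\{y/2<u\le y\}}$ for $y>a_0$.

Since $1/w_j\ge\ell_{j-1}$, we have $\|\chi_\om G_y\|_\infty\lesssim y$. For the same reason \eqref{bump} shows that $T_Q$ of the first term is $O(a_0)$. By Lemma \ref{diff}(i),
\[
\|G_{a_0}\|_2\lesssim\|F\Id_{\{u>a_0\}}\|_2+\|F-F_{B,Q^\circ}\|_2+R_j^{-\eta/4}\|F\|_2.
\]
So for each $y$, Lemma \ref{energy} gives $\sum\|G_y\|_2^2\lesssim\|f\|_2^2$, the sum being over all nodes. By \eqref{dom} and the Carleson--Hunt theorem,
\[
\sum\big\|\sup_Q|T_QG_y|\big\|_4^4\lesssim\sum\sum_\om\|\chi_\om G_y\|_4^4\lesssim y^2\|f\|_2^2.
\]
Thus $|T_QG_y|\le y^{1/4}$ outside a set of measure $\lesssim y\|f\|_2^2$. We discard these sets for all $y\le a_*$. Then the first two terms of \eqref{layers} contribute $O(a^{1/4})$ whenever $a\le a_*$.

Suppose $\sigma_P(x)\le a\le a_*$. Then $a_0\le a$. Also, the means of $|F|$ over balls centered at $x$ of radius at least $1/w_j$ are $O(a)$, so $M(\chi_\om(F\Id_{\{u>a\}}))(x)\lesssim a$. Apply Lemma \ref{dir}(iii) at the height $a^{c}$ with $c$ small, and sum using Lemma \ref{energy}(i). The last term of \eqref{layers} then contributes $O(a^c)$ outside a set of measure $\lesssim a^c\|f\|_2^2$. Summing these measures over $a\le a_*$ proves \eqref{j1}.

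For \eqref{j2}, the cubes $B$ of the nodes with $a_0>1/a_*$ have negligible union, by \eqref{bessel}. To each other node and each $\om$ assign the function
\[
h=\chi_\om(F\Id_{\{u>a_*\}})\ \text{ if }a_0\le a_*,\qquad h=\chi_\om(1-\chi^\circ)F\ \text{ if }a_*<a_0\le1/a_*,
\]
with $\om_h=\om/|\om|$. Lemmas \ref{energy} and \ref{diff}(i) give $\sum\|h\|_2^2\lesssim(\log N)\|f\|_2^2$. In both cases
\[
|h|\lesssim a_*+Mf+Me_{B,P,\om},\qquad|T_QF|\lesssim a_*^{1/4}+Mf+Me_{B,P,\om}+\cC^{A\om}h,
\]
by \eqref{layers} in the first case and \eqref{bump} in the second. Finally, remove from each $h$ a part bounded by $CMe_{B,P,\om}$, so that the rest is $\lesssim a_*+Mf$. By Lemma \ref{grid}, the functions $Me_{B,P,\om}$ and the Carleson maximal functions of the removed parts are all at most $N^{-c}$ outside a negligible set.
\end{proof}

\subsection{Sums along nested cubes}
We use the John--Nirenberg iteration in the following form.

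\begin{lemma}\label{JN}
For $l\le j_1$ let $X_l$ be constant on the cubes of $\cD_{l-1}$. Suppose that for each $j\le j_1$, the set $\{\max_i|\sum_{l=i}^jX_l|>y\}$ has density at most $\gamma$ in every cube of $\cD_j$. Consider the set of points where, for some $i$, we have $|\sum_{l=i}^{j_1}X_l|>2ky$ and $|X_l|\le y$ for $i\le l\le j_1$. This set has density at most $\gamma^k$ in every cube of $\cD_{j_1}$.
\end{lemma}

\begin{proof}
Add the terms in order of decreasing $l$, and restart whenever the current sum exceeds $y$ in modulus. At the points in question there are at least $k$ restarts. Each has conditional probability at most $\gamma$.
\end{proof}

\begin{proposition}\label{chain}
Outside a negligible set, the conditions $M_{3/2}f(x)\lesssim b^2$ and $\cC_\cH(x)\le b$ imply the following. For all $\xi\in U$ and $1\le i\le j\le L$, with $\sigma=\sigma_{Q_{i-1}(\xi)}(x)$,
\[
\Big|\sum_{l=i}^jT_{Q_l(\xi)}f(x)\Big|\lesssim\begin{cases}\sigma^c+R_i^{-c},&\sigma\le a_*,\\ 1,&\sigma>a_*.\end{cases}
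\]
\end{proposition}

\begin{proof}
Sort the indices $l\in[i,j]$ by the value of $\sigma_{Q_{l-1}(\xi)}(x)$. For each dyadic $a\le a_*$ there is one class for the values in $(a/2,a]$, and there is a top class for the values above $a_*$. Indices with value zero are handled by \eqref{j1}.

Each class is an interval. Its largest index $l_0$ is handled by Lemma \ref{jump}. There is an $(a/2)$-maximal box $(I,Q)$ with $x\in3I$ and $Q\subset Q_{l_0-1}(\xi)$; for the top class we take an $a_*$-maximal box. For the other indices of the class, $Q_l(\xi)$ is the ancestor $Q_l\in\cQ_l$ of $Q$. So it suffices to control, for each such box, the partial sums of $T_{Q_l}f$ on $3I$. Let $Q\in\cQ_{j_1}$ and $\zeta=c_Q$.

\emph{The class of $a\le a_*$.} There are $O(\log(1/a))$ indices with $R_l<1/a$, and we use \eqref{j1} for them. For the other $l\le j_1$, let $X_l$ be the function of Lemma \ref{diff}(ii) for $Q_l$ and $\zeta$, multiplied by $\Id_{\{a_0(B_l,Q_{l-1})\le a\}}$. These are martingale differences. By \eqref{V} and Lemma \ref{energy}(ii), $\E_m\sum_{l\le m}|X_l|^2\lesssim a^2$ for every $m$. So Doob's inequality verifies the hypothesis of Lemma \ref{JN} with $\gamma\sim a^2/y^2$.

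Outside the sets already discarded, and as long as $\sigma_{Q_{l-1}}(x)\le a$, we have $X_l=e^{-ix\cdot\zeta}T_{Q_l}f+O(R_l^{-c})$. By \eqref{j1} it follows that $|X_l|\le y:=Ca^c$, where we may take $c\le1/4$. Apply Lemma \ref{JN} with $k=2$ and sum over the boxes using \eqref{bessel}. The exceptional set has measure
\[
\lesssim(a/y)^4a^{-2}\|f\|_2^2\lesssim a\|f\|_2^2,
\]
and the union over $a\le a_*$ is negligible. Outside it, the class contributes $O(a^c\log(1/a))$, plus $O(R_l^{-c})$ for each of its indices. Summing over $a\le\min(2\sigma,a_*)$ gives the required bound for these classes.

\emph{The top class.} Let $\om_l=\om(Q_l)$ and $g=e^{-ix\cdot\zeta}f$, and put
\[
\tau_l=\psi_l(A\zeta\cdot D)\,\chi\big((D+\zeta-\om_l)/w_l\big).
\]
By Lemma \ref{flat} and \eqref{osc}, $\E_{l-1}\tau_lg$ differs from $e^{-ix\cdot\zeta}T_{Q_l}f$ by an error, uniformly in the box. We claim that for every $m$ and $h$,
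\begin{equation}\label{tree}
\Big\|\max_i\Big|\sum_{l=i}^m\E_{l-1}\tau_lh\Big|\Big\|_{3/2}\lesssim\|h\|_{3/2}.
\end{equation}
By \eqref{osc} we may drop $\E_{l-1}$. Put $\Delta_l=\chi(D/3w_l)-\chi(D/r_l)$. Since $\psi_l(0)=0$, we have $|\tau_lh-\tau_l\Delta_lh|\lesssim R_l^{-\eta}Mh$. The $\Delta_l$ live on widely separated annuli. Each $\tau_l$ is a bump multiplier times a difference of two averages of half-space multipliers, all with the same normal $A\zeta$. So the Littlewood--Paley inequality and the vector-valued bounds for $M$ and the Hilbert transform give $\|\sum_{l\le m}\tau_l\Delta_lh\|_{3/2}\lesssim\|h\|_{3/2}$. The partial sum over $l\ge i$ is $\chi(D/6w_i)$ applied to this function. This proves \eqref{tree}.

Let $X_l=\E_{l-1}\tau_lg$ on those cubes of $\cD_l$ that contain a point with $M_{3/2}f\lesssim b^2$, and let $X_l=0$ elsewhere. On such a cube $B\in\cD_m$ apply \eqref{tree} to $g\Id_{3B}$. The rest of $g$ contributes $O(b^2)$ on $B$, by the decay of the kernels. So the hypothesis of Lemma \ref{JN} holds with $y=Cb$ and $\gamma=1/2$. By \eqref{j2}, $|X_l(x)|\le Cb$ at the points under consideration, provided $\beta_0$ is small. Take $k\sim1/b$. All partial sums are then $O(1)$ outside a set of total measure $\lesssim2^{-k}a_*^{-2}\|f\|_2^2$. This is negligible for $N\ge N_0(\beta)$.
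\end{proof}

\subsection{Proof of Proposition \ref{blocks}}
Call a cube $Q\in\cQ_j$ meeting $U$ \emph{marked at $x$} if $\sigma_Q(x)>R_j^{-\kappa}$. This does not depend on $A$. By \eqref{bessel}, the number of marked cubes has integral $\lesssim R_j^{2\kappa}\|f\|_2^2$.

Let $B_j\in\cD_j$ contain $x$. Discard $(A,x)$ if, for some $j\ge1$, the event in \eqref{res} occurs for a point of $\Xi(B_j)$ and the center of a marked cube at distance more than $w_j/4$ from it. The discarded set has measure $\lesssim\sum_jR_j^{3\kappa-1/15}\|f\|_2^2$, so it is negligible.

Fix $(A,x)$ outside all the negligible sets, with $M_{3/2}f(x)\lesssim b^2$ and $\cC_\cH(x)\le b$, and fix $t$. We may assume that $\Sigma=U\cap\{\rho_A=t\}$ is nonempty, since otherwise every block vanishes. Say that $\xi\in\Sigma$ \emph{serves} $j$ if $\Xi(B_j,A,t)\subset B(\xi,w_j/2)$. In that case \eqref{serve} shows that the $j$th block equals $T_{Q_j(\xi)}f(x)+O(R_j^{-c})$. We make two observations.
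\begin{enumerate}
\item Every $j$ is served by some $\xi$. Indeed, $\Xi(B_j,A,t)$ is either empty, or has diameter at most $w_j/4$ and lies within $O(R_j^{-2/3})$ of $\Sigma$.
\item If $\xi\in\Sigma$ and $Q=Q_j(\xi)$ is marked, then $\xi$ serves $j$. Indeed, $|\rho_A(c_Q)-t|\lesssim r_j$, so every point of $\Xi(B_j,A,t)$ is within $w_j/4$ of $c_Q$.
\end{enumerate}

Start with $j=L$. Choose $\xi$ serving $j$, and let $[i,j]$ be the longest run of indices ending at $j$ that $\xi$ serves. If $i>1$, then $Q_{i-1}(\xi)$ is not marked, so $\sigma_{Q_{i-1}(\xi)}(x)\le R_{i-1}^{-\kappa}\le a_*$. By Proposition \ref{chain} the run contributes $O(R_{i-1}^{-c})$. Repeat with $j=i-1$. The last run has $i=1$ and contributes $O(1)$. Therefore
\[
\Big|\sum_{j=1}^L\psi_j(\rho_A(D)-t)f(x)\Big|\lesssim1+\sum_iR_i^{-c}\lesssim1
\]
uniformly in $t$ and $L$. This proves Proposition \ref{blocks}, and with it Theorems \ref{fine}, \ref{general} and \ref{main}. \qed

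\section{Appendix A: Proof of Lemma \ref{L4}}

We first show that if $\wh g$ is supported in $\{|\xi|\lesssim1\}$, then
\begin{equation}\label{LS}
\int_\cK\|e^{i\tau\rho_A(D)}g\|_4^4\,dA\lesssim\log(2+|\tau|)\|g\|_4^4 .
\end{equation}
We follow the planar argument of Fefferman \cite{F73} and C\'ordoba \cite{Co}; see \cite{Sc} for biorthogonality on quadratic manifolds. We may assume $\tau\ge2$. Take a Schwartz weight $W\ge\Id_\cK$ on the symmetric matrices with compactly supported Fourier transform. Split $g$ smoothly into pieces $g_\theta$ on cubes of side $\tau^{-1/2}$, and put $u_\theta=e^{i\tau\rho_A(D)}g_\theta$.

Expand $\iint|\sum u_\theta|^4W\,dx\,dA$. The integral in $x$ forces the frequencies to have the form $\xi\pm a$ in two factors and $\xi\pm a'$ in the two conjugate factors. The integral in $A$ then forces $a\otimes a-a'\otimes a'=O(1/\tau)$, so $|a-a'||a+a'|\lesssim1/\tau$. Thus the two pairs of cubes agree up to $O(1)$ neighbors, and the integral is $\lesssim\iint(\sum|u_\theta|^2)^2W$.

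Let $k(x)=\tau^{-n/2}(1+\tau^{-1/2}|x|)^{-n-1}$ and $G_\theta=k*|g_\theta|^2$. Then $|u_\theta(x)|^2\lesssim(1+|A|)^CG_\theta(x+\tau Ac_\theta)$. For $\theta\ne\theta'$ put $y=\tau(c_\theta-c_{\theta'})$, so that $\tau^{1/2}\le|y|\lesssim\tau$. The image of the measure $(1+|A|)^{2C}W\,dA$ under $A\mapsto Ay$ has density
\[
\lesssim|y|(|y|+|x|)^{-n-1}\lesssim(\tau^{1/2}+|x|)^{-n}(1+|x|/\tau)^{-1}.
\]
The last function does not depend on $\theta,\theta'$ and has integral $O(\log\tau)$. So the left side of \eqref{LS} is $\lesssim(\log\tau)\|\sum G_\theta\|_2^2$. Since $\sum|g_\theta|^2\lesssim k*|g|^2$, this proves \eqref{LS}.

Now let $4^m\le t<4^{m+1}$, and let $f_m$ be a suitable Littlewood--Paley piece of $f$ at frequency $\sim2^m$. Fourier inversion gives
\[
|S_{t,N}f-S_{t,4}f|\lesssim\int(1+|\tau|)^{-1}(1+|\tau|/N)^{-1}\big|e^{i\tau4^{-m}\rho_A(D)}f_m\big|\,d\tau .
\]
The lemma follows from \eqref{LS} after rescaling, together with $S_{*,4}f\lesssim Mf$ and $\sum_m\|f_m\|_4^4\lesssim\|f\|_4^4$. \qed

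\section{Appendix B: Proof of Lemma \ref{inverse}}

Write $\partial_a\alpha(\tau)=\alpha(\tau+a)-\alpha(\tau)$. We begin with a one-dimensional statement.

\begin{lemma}\label{rect}
Let $\alpha$ be a real function on a subset of $[-1,1]$. Let $\gamma$ be the measure of the set of $(\tau,a,a')$ for which $\partial_a\partial_{a'}\alpha(\tau)$ and $\partial_a\partial_{a'}[\tau\alpha(\tau)]$ are defined and at most $1$ in modulus. Then $\alpha$ takes values in a single unit interval on a set of measure $\gtrsim\gamma^4$.
\end{lemma}

\begin{proof}
For such a triple put $p(a)=\partial_a\alpha(\tau)$. The identity
\[
\partial_a\partial_{a'}[\tau\alpha(\tau)]=ap(a')+a'p(a)+(\tau+a+a')\partial_a\partial_{a'}\alpha(\tau)
\]
shows that $|ap(a')+a'p(a)|\le2$. Remove the triples with $\min(|a|,|a'|)<\gamma/100$. Then remove those for which the section over $(\tau,a)$ has measure less than $\gamma/100$. At least half of the measure remains.

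Fix $\tau$ and $a_1'$ such that the set $\mathcal A$ of those $a$ for which $(\tau,a,a_1')$ remains has measure $\gtrsim\gamma$. With $m=-p(a_1')/a_1'$ we have $p(a)/a=m+O(\gamma^{-2})$ for $a\in\mathcal A$. Put $\phi(t)=\alpha(t)+mt$. For $a\in\mathcal A$ and every $a'$ in the section over $(\tau,a)$,
\[
\phi(\tau+a+a')-\phi(\tau+a)=p(a')+ma'+O(1)=O(\gamma^{-2}).
\]
So $\phi$ is within $O(\gamma^{-2})$ of $\phi(\tau+a)$ on a set of measure $\gtrsim\gamma$. Consequently the numbers $\phi(\tau+a)$, $a\in\mathcal A$, lie in $O(1/\gamma)$ intervals of length $O(\gamma^{-2})$. But $\phi(\tau+a)=\phi(\tau)+2p(a)+O(\gamma^{-2})$. Hence the numbers $\alpha(\tau+a)$, $a\in\mathcal A$, lie in $O(\gamma^{-3})$ unit intervals, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{inverse}]
Let $X(h)$ be the left side, and let $\|h\|_2=1$. For $H\ge1$, the function $g=|h|\Id_{\{|h|>H\}}$ has $\|g\|_1\le1/H$. By the Fourier slice theorem,
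\[
X(h\Id_{\{|h|>H\}})\le\E\int|\wt g_v(y,0)|^2dy\lesssim\int|\wh g(\xi)|^2\frac{d\xi}{|\xi|}\lesssim H^{-2/n}.
\]
So it suffices to prove $X(h)\lesssim\e^c$ when $|h|\le1$, and then to take $H$ to be a small power of $1/\e$.

We pass to a dual function, as is common in additive combinatorics. Put $u(y+\tau v)=\wt h_v(y,\alpha(y))e^{i\tau\alpha(y)}$, with $u=0$ where $\alpha$ is undefined. Then $|u|\le2$ and $X(h)=\E\int h\bar u$. If $(u',v')$ is an independent copy of $(u,v)$, the Cauchy--Schwarz inequality gives
\[
X(h)^2\lesssim\E\,\E'\Big|\int\chi\,u\,\overline{u'}\Big|.
\]
Fix $u$, and take coordinates with $v=e_1$. Then $v'$ is parallel to $(m,\varpi)$ with $\varpi\in S^{n-2}$, and its law is $\lesssim dm\,d\varpi$. For $K\ge1$, the event $|m|>K$ contributes $O(1/K)$.

Otherwise write $x=(x_1+m\tau,\,y+\tau\varpi)$ with $y\in\R^{n-1}$ and $y\perp\varpi$. On the support of $\chi$ we have $|y|\le2$ and $|x_1|\le4K$. As a function of $\tau$, $u'$ is a bounded multiple of a character, and $\chi$ is an integrable superposition of characters. Hence $|\int\chi u\overline{u'}|\lesssim\int_{|y|\le2}\int_{|x_1|\le4K}Z\,dx_1dy$, where
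\[
Z=\sup_{\la\in\R}\Big|\int k(\tau)e^{i\alpha(y+\tau\varpi)(x_1+m\tau)-i\la\tau}d\tau\Big|,\qquad k(\tau)=u(0,y+\tau\varpi).
\]
The function $k$ is supported in $[-1,1]$. By Bernstein's inequality, $Z^4$ is at most a constant times the integral in $\la$ of the fourth power of the same expression.

Expand this fourth power and integrate against $W(x_1/K,m/K)$, where $W\ge\Id_{[-4,4]^2}$ is a Schwartz function with Fourier support in the unit ball. Only the triples counted in Lemma \ref{rect}, for the function $\tau\mapsto\alpha(y+\tau\varpi)$, survive. So the integral of $Z$ over $|x_1|,|m|\le4K$ is $\lesssim K^2\gamma(y,\varpi)^{1/4}$. By Lemma \ref{rect} and the hypothesis on $\alpha$,
\[
\iint\gamma(y,\varpi)^8\,dy\,d\varpi\lesssim\iint_{|y_1|,|y_2|\le3}\frac{\Id_{\{|\alpha(y_1)-\alpha(y_2)|\le1\}}}{|y_1-y_2|^{n-2}}\,dy_1dy_2\lesssim\e^{1/(n-1)}.
\]
Thus $X(h)^2\lesssim K^{-1}+K^2\e^{1/(32(n-1))}$, and we optimize in $K$.
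\end{proof}

\begin{thebibliography}{99}

\bibitem{Ca} A. Carbery, \emph{The boundedness of the maximal Bochner--Riesz operator on $L^4(\R^2)$}, Duke Math. J. 50 (1983).

\bibitem{CIW} A. Carbery, M. Iliopoulou and H. Wang, \emph{Some sharp inequalities of Mizohata--Takeuchi-type}, arXiv:2302.11877.

\bibitem{CRV} A. Carbery, J. L. Rubio de Francia and L. Vega, \emph{Almost everywhere summability of Fourier integrals}, J. London Math. Soc. 38 (1988).

\bibitem{C} L. Carleson, \emph{On convergence and growth of partial sums of Fourier series}, Acta Math. 116 (1966).

\bibitem{CDR} M. Christ, J. Duoandikoetxea and J. L. Rubio de Francia, \emph{Maximal operators related to the Radon transform and the Calder\'on--Zygmund method of rotations}, Duke Math. J. 53 (1986).

\bibitem{Co} A. C\'ordoba, \emph{The Kakeya maximal function and the spherical summation multipliers}, Amer. J. Math. 99 (1977).

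\bibitem{F71} C. Fefferman, \emph{The multiplier problem for the ball}, Ann. of Math. 94 (1971).

\bibitem{F73} C. Fefferman, \emph{A note on spherical summation multipliers}, Israel J. Math. 15 (1973).

\bibitem{GOW} S. Gan, C. Oh and S. Wu, \emph{New bounds for Stein's square functions in higher dimensions}, arXiv preprint (2021).

\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. 219 (2020).

\bibitem{He} C. Herz, \emph{On the mean inversion of Fourier and Hankel transforms}, Proc. Nat. Acad. Sci. U.S.A. 40 (1954).

\bibitem{H} R. Hunt, \emph{On the convergence of Fourier series}, in Orthogonal Expansions and their Continuous Analogues, Southern Illinois Univ. Press, 1968.

\bibitem{HY} R. Hunt and W.-S. Young, \emph{A weighted norm inequality for Fourier series}, Bull. Amer. Math. Soc. 80 (1974).

\bibitem{KT} C. Kenig and P. Tomas, \emph{Maximal operators defined by Fourier multipliers}, Studia Math. 68 (1980).

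\bibitem{LT} M. Lacey and C. Thiele, \emph{A proof of boundedness of the Carleson operator}, Math. Res. Lett. 7 (2000).

\bibitem{LW} X. Li and S. Wu, \emph{On almost everywhere convergence of planar Bochner--Riesz means}, arXiv:2407.20887.

\bibitem{Ry} J. Ryu, \emph{On almost everywhere convergence of Bochner--Riesz means below the critical index}, arXiv:2305.01760.

\bibitem{Sc} R. Schippa, \emph{Square function estimates for cones over quadratic manifolds}, arXiv:2502.13275.

\bibitem{St58} E. M. Stein, \emph{Localization and summability of multiple Fourier series}, Acta Math. 100 (1958).

\bibitem{St61} E. M. Stein, \emph{On limits of sequences of operators}, Ann. of Math. 74 (1961).

\bibitem{Str} J.-O. Str\"omberg, \emph{Maximal functions associated to rectangles with uniformly distributed directions}, Ann. of Math. 107 (1978).

\bibitem{Zh} C. Zhang, \emph{Bochner--Riesz means and the Lusin conjecture on closed manifolds}, arXiv:2612.26928.

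\end{thebibliography}

\end{document}
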